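# Topological cyclic homology is functorial in polynomial functors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spaces $\Omega^\infty TC$ and $\Omega^\infty TR$ are coherently functorial in polynomial functors between stable ∞-categories with bounded below $THH$, and that the cyclotomic trace is natural for these functors. This holds integrally and after $p$-completion. The proof constructs both spaces from unstable categorical data by Goodwillie calculus. We deduce that the cyclotomic trace of any qcqs scheme is a map of λ-rings, and that Witt vectors of arbitrary rings are functorial in polynomial functors. In contrast, the functoriality of Witt vectors in polynomial laws has no product-compatible lift to $TR$.

## 1. Introduction

Dotto, Moi and Patchkoria [DMP] proved that the Witt vectors $W(A)=\pi_0TR(A)$ of commutative rings are functorial in multiplicative polynomial laws. They pointed out that the relation to polynomial *functors*, which act on K-theory, was unclear.

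The strongest earlier results I know of are the following.

- Barwick, Glasman, Mathew and Nikolaus [BGMN] proved that the K-theory space is functorial in polynomial functors of stable ∞-categories.
- Hilman and Ramzi [HR] refined the key step of that proof to localizing motives. They also constructed multiplicative norms on an equivariant $THH$, compatible with the Dennis trace.
- In characteristic zero, the Chern character to negative cyclic homology respects λ-operations [CHW]. For $p$-complete commutative rings, operations natural in the ring can be transported from K-theory to $p$-adic $TC$ by descent, using [CMM].

None of these gives a map on $TC$ or $TR$ for a general polynomial functor. The usual method of first constructing a map on $THH$ is unavailable: the trace of $\Lambda^2\varphi$ is not determined by the trace of $\varphi$.

### Notation

Let $\mathrm{Cat}^{\rm perf}\subset\mathrm{Cat}^{\rm poly}$ have as objects the small idempotent-complete stable ∞-categories. Their morphisms are, respectively, the exact functors and the *polynomial* functors, meaning those that are $d$-excisive for some $d$. Polynomial functors need not preserve zero. Write $K\colon\mathrm{Cat}^{\rm poly}\to\mathcal S$ for the K-theory space of [BGMN].

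Call $C$ *bounded* if $THH(C)$ is bounded below. This is the usual hypothesis of [NS]. It holds for $\mathrm{Perf}(R)$ if $R$ is a connective ring spectrum, and for $\mathrm{Perf}(Z)$ if $Z$ is a quasi-compact quasi-separated (qcqs) scheme. For bounded $C$ we have [NS, Mc, KMN]
$$TC(C)=\mathrm{map}_{\rm CycSp}(\mathbb S,THH(C)),\qquad TR(C)=\mathrm{map}_{\rm CycSp}(\widetilde{THH}(\mathbb S[t]),THH(C)).$$
Here $TR$ is the big version. We write $TR^{\le n}$ for its truncation to the set $\{1,\dots,n\}$.

### Results

**Theorem A.** *There are functors $\mathbf{TC},\mathbf{TR}\colon\mathrm{Cat}^{\rm poly}\to\mathcal S$ and natural transformations*
$$K\longrightarrow\mathbf{TC}\longrightarrow\mathbf{TR}$$
*whose restrictions to bounded categories and exact functors are the cyclotomic trace $K\to\Omega^\infty TC$ and the canonical map $\Omega^\infty TC\to\Omega^\infty TR$. The maps $F_*$ induced by polynomial functors $F\colon C\to D$ of bounded categories have the following properties.*

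1. *On $TR$, the map $F_*$ commutes with the Frobenius maps. It sends the class of an endomorphism $\varphi$ to the class of $F(\varphi)$.*
2. *If $F$ is $d$-excisive, $d\geq1$, then $F_*$ on $TR$ is the limit of maps $\Omega^\infty TR^{\le dn}(C)\to\Omega^\infty TR^{\le n}(D)$.*
3. *A cofibre sequence $F'\to F\to F''$ of polynomial functors gives $F_*\simeq F'_*+F''_*$.*
4. *A biexact functor, regarded as a quadratic functor on the product, induces the usual pairing.*

*The same holds with the spectra $TC$, $TR$ and $TR^{\le n}$ replaced by their $p$-completions.*

The functors are defined on unbounded categories too, but I do not identify their values there.

The construction rests on a description of $TR$ and $TC$ that involves no circle action and no Tate construction. For a finite spectrum $W$, consider the coend of spaces
$$U_C(W)=\int^{c\in C}\Omega^\infty\big(W\otimes\mathrm{map}_C(c,c)\big).$$
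Let $P_n$ denote Goodwillie's $n$-excisive approximation.

**Theorem B.** *For bounded $C$ there are natural equivalences*
$$\Omega^\infty TR^{\le n}(C)\simeq (P_nU_C)(\mathbb S),\qquad \Omega^\infty TC(C)\simeq\lim_{\Gamma_I}\ \lim_n\ (P_nU_C)(\mathbb S^{\oplus I}).$$
*The outer limit runs over the free monoids $\Gamma_I$ on nonempty finite sets, with the functoriality constructed in §3.*

Applications are given in §7.

Two earlier ideas enter the proof. Extending a functor by localizing on the polynomial category is the strategy of [BGMN]. That $TR$ is a Taylor tower in a coefficient variable is due to Lindenstrauss and McCarthy [LM], for the K-theory of rings. Harpaz, Nikolaus and Saunier [HNS] study stable categories with a bimodule, compute the first derivative of the unstable coend, and announce a generalization of [LM]. We compute all derivatives directly, and use neither [LM] nor the announced results.

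To obtain presentable functor categories, we allow functors to take values in the spaces and spectra of a larger universe.

## 2. Polynomial completion in families

We treat the integral and $p$-complete cases together. In the integral case, "complete" is no condition and the words "mod $p$" are to be ignored. In the other case, "complete" means $p$-complete.

We use basic Goodwillie calculus [G], [HA, §6.1]. In particular, a composite of a $d$-excisive and an $n$-excisive functor between stable categories is $dn$-excisive [BGMN, §2.2].

Let $A$ be stable. A map $G\to G'$ in $\mathrm{Fun}(A,\mathcal S)$ is an *$n$-equivalence* if $P_n\Sigma^\infty_+G\to P_n\Sigma^\infty_+G'$ is an equivalence mod $p$. Equivalently, it induces an equivalence on maps into $\Omega^\infty E$ for every $n$-excisive $E\colon A\to\mathrm{Sp}$ with complete values. These are the maps inverted by a colimit-preserving functor of presentable categories. They therefore define an accessible localization $L_n$ [HTT, 5.5.4.15–16], whose local objects we call *$n$-local*.

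The *multilinearization* of a functor $A_1\times\dots\times A_k\to\mathrm{Sp}$ is its initial map to a functor exact in each variable. It is computed by taking the reduced part and applying $P_1$ in each variable. Thus it commutes with colimits, external tensor products, and restriction along exact functors in each variable. The linearization of $\Sigma^\infty_+\Omega^\infty\colon\mathrm{Sp}\to\mathrm{Sp}$ is the identity.

**Lemma 2.1.**

(a) *Restriction along a $d$-excisive functor of stable categories takes $n$-local functors to $m$-local functors for $m\ge dn$.*

(b) *Restriction along an exact functor commutes with $L_n$.*

(c) *$L_n$ preserves finite products.*

(d) *Let $G\to G'$ be an equivalence at $0$. Suppose that, for all $k\ge1$, the map*
$$\Sigma^\infty_+G(x_1\oplus\dots\oplus x_k)\to\Sigma^\infty_+G'(x_1\oplus\dots\oplus x_k)$$
*is an equivalence mod $p$ after multilinearization. Then $G\to G'$ is an $n$-equivalence for all $n$.*

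(e) *In the integral case, $L_nG\simeq P_nG$ if $G(0)\simeq *$.*

*Proof.* (a) Let $u$ be $d$-excisive. If $E$ is $n$-excisive and complete, then $Eu$ is $m$-excisive and complete. So the left adjoint $u_!$ of restriction takes $m$-equivalences to $n$-equivalences. The claim follows by adjunction.

(b) Such a restriction commutes with $P_n$, so it preserves $n$-equivalences. It preserves local objects by (a).

(c) On space-valued functors $P_n$ preserves finite products, so the $n$-excisive functors form an exponential ideal. Hence, if $E$ is $n$-excisive and complete, so is the internal mapping object $E^{G''}$ for any $G''$. It follows that $n$-equivalences are stable under $-\times G''$.

(d) These multilinearizations are the multilinearized cross effects, which classify the homogeneous layers of the Taylor tower.

(e) The map $G\to P_nG$ is an $n$-equivalence. By Goodwillie's delooping theorem [HA, §6.1.2], $P_jG$ is the fibre of a map $P_{j-1}G\to\Omega^\infty E_j$ with $E_j$ homogeneous of degree $j$. Hence $P_nG$ is $n$-local. ∎

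A *weighted family* is a locally cocartesian fibration $\mathcal E\to\mathcal B$ with stable fibres, together with an integer $n(b)\ge1$ for each object $b$. We require each transport functor $\alpha_!\colon\mathcal E_a\to\mathcal E_b$ to be $d$-excisive for some $d$ with $d\,n(b)\le n(a)$.

**Lemma 2.2.** *For a weighted family, every $G\colon\mathcal E\to\mathcal S$ has an initial map $G\to LG$ to a functor that is $n(b)$-local on each fibre $\mathcal E_b$. Moreover*
$$(LG)|_{\mathcal E_b}\simeq L_{n(b)}(G|_{\mathcal E_b}).$$
*Consequently, $L$ commutes with restriction along maps of weighted families that preserve weights and are exact on fibres.*

*Proof.* Let $j_b\colon\mathcal E_b\to\mathcal E$ be the fibre inclusion. Define $L$ by localizing at the images under all the $(j_b)_!$ of generating $n(b)$-equivalences.

Let $H$ be $n(b)$-local on $\mathcal E_b$. For $e\in\mathcal E_a$ and $e'\in\mathcal E_b$ we have
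$$\mathrm{Map}_{\mathcal E}(e,e')\simeq\mathop{\rm colim}_{\alpha\in\mathrm{Map}(a,b)}\mathrm{Map}_{\mathcal E_b}(\alpha_!e,e').$$
So the right Kan extension of $H$ satisfies
$$j_a^*(j_b)_*H\simeq\lim_{\alpha\in\mathrm{Map}(a,b)}H\circ\alpha_! .$$
This is $n(a)$-local by Lemma 2.1(a). Therefore
$$\mathrm{Map}(j_b^*LG,H)\simeq\mathrm{Map}(LG,(j_b)_*H)\simeq\mathrm{Map}(G,(j_b)_*H)\simeq\mathrm{Map}(j_b^*G,H).$$
Since $j_b^*LG$ is local, this proves the formula. The last assertion follows from Lemma 2.1(b). ∎

## 3. The construction

### Coefficients

Let $\mathfrak F$ be the category of free monoids $\Gamma=\Gamma_I$ on nonempty finite sets $I$. Its morphisms are the homomorphisms sending letters to nonempty words. Write $|f|$ for the maximal length of the image of a letter, and $\Gamma_k$ for the free monoid on $\{1,\dots,k\}$.

A tuple of profunctors $N_s\colon C^{op}\times C\to\mathcal S$, $s\in I$, freely generates an ∞-category over $B\Gamma$ with fibre $C$. Its morphisms over a word $w$ form the composite profunctor $N_w$. This construction identifies the ∞-category of such tuples, with $C$ varying, with that of exponentiable fibrations over $B\Gamma$. On objects this is [AF, Main Theorem 1], since $B\Gamma$ is free on a graph. On morphisms it holds because an exponentiable fibration over $B\Gamma$ is the colimit of its restrictions to the vertex and the edges of that graph.

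Pullback of fibrations makes these categories coherently functorial in $\Gamma$. A morphism $f\colon\Gamma'\to\Gamma$ sends $(N_s)_s$ to $(N_{f(s')})_{s'}$.

For stable $C$, let $\mathrm{Bimod}(C)$ be the category of biexact functors $C^{op}\times C\to\mathrm{Sp}$. The functor $\Omega^\infty$ embeds it fully faithfully into profunctors. Since $\Omega^\infty M(x,-)$ is a filtered colimit of corepresentables, the composite of $\Omega^\infty M$ and $\Omega^\infty M'$ is $\Omega^\infty(M\otimes_CM')$, where
$$(M\otimes_CM')(x,z)=\int^yM(x,y)\otimes M'(y,z).$$
So tuples of bimodules are preserved by pullback. We write $M_w$ for the tensor product of bimodules along a word $w$.

For a polynomial functor $F$, let $|F|$ be the least $d\ge1$ such that $F$ is $d$-excisive. Define $\mathcal B$ to have objects $(\Gamma,C,n)$ with $n\ge1$. A morphism $(\Gamma,C,n)\to(\Gamma',C',n')$ consists of $f\colon\Gamma'\to\Gamma$ and a polynomial functor $F\colon C\to C'$ such that
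$$n\ge|f|\,|F|\,n'.$$
This is a subcategory of $\mathfrak F^{op}\times\mathrm{Cat}^{\rm poly}\times(\mathbb N,\ge)$.

Unstraightening the pullback functoriality gives $\mathcal E\to\mathcal B$, with fibre $\mathrm{Bimod}(C)^I$ over $(\Gamma_I,C,n)$. A morphism $M\to M'$ over $(f,F)$ is a tuple of natural maps of *spaces*
$$\Omega^\infty M_{f(s')}(x,y)\to\Omega^\infty M'_{s'}(Fx,Fy).$$

**Lemma 3.1.** *With weights $n$, this is a weighted family.*

*Proof.* Let $F_\sharp\colon\mathrm{Fun}(C^{op}\times C,\mathrm{Sp})\to\mathrm{Bimod}(C')$ be left adjoint to restriction. The morphisms out of $M$ over $(f,F)$ are corepresented by the tuple
$$\big(F_\sharp\Sigma^\infty_+\Omega^\infty M_{f(s')}\big)_{s'}.$$
So the fibration is locally cocartesian. The functor $M\mapsto M_w$ is the diagonal of a multi-exact functor, so its degree is at most the length of $w$.

It remains to show that $M\mapsto F_\sharp\Sigma^\infty_+\Omega^\infty M$ is $d$-excisive for $d=|F|$. Put $Q_d=P_d(\Sigma^\infty_+\Omega^\infty)\colon\mathrm{Sp}\to\mathrm{Sp}$. Since $M(x,-)$ is exact, the map $\Sigma^\infty_+\Omega^\infty M\to Q_dM$ is the $d$-excisive approximation in the second variable. Every restricted bimodule $M'(F-,F-)$ is $d$-excisive in that variable. Hence $F_\sharp$ inverts this map. Finally, $M\mapsto F_\sharp Q_dM$ is $d$-excisive because $F_\sharp$ is exact. ∎

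### The unstable trace

Let $\Gamma[q]$ be the category with objects $0,\dots,q$ in which a morphism $i\to j$ is a word of $\Gamma$, required to be nonempty if $i>j$. It lies over $B\Gamma$ and is functorial in $[q]\in\Delta$ and $\Gamma\in\mathfrak F$. For a category $\mathcal A$ over $B\Gamma$, put
$$G_q(\mathcal A)=\mathrm{Map}_{/B\Gamma}(\Gamma[q],\mathcal A),\qquad G(\mathcal A)=|G_\bullet(\mathcal A)|.$$
This defines in particular a functor $G\colon\mathcal E\to\mathcal S$.

The category $\Gamma[q]$ is free on the quiver $0\to\dots\to q$ with an additional edge $q\to0$ for each letter. Thus a point of $G_q$ is a chain $c_0\to\dots\to c_q$ together with points of all the $N_s(c_q,c_0)$. Compatibly with the cosimplicial structure, $\Gamma[q]$ is obtained by gluing to $[q]$ one join $[q]\star[q]$ for each letter, along its two halves. So $G_\bullet$ is the usual bar construction for a coend:
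$$G(N)\simeq\int^{c\in C}\prod_sN_s(c,c).\tag{1}$$
On $0$-simplices, a morphism $f$ of $\mathfrak F$ acts by composing along the words $f(s')$. For the tuple of zero bimodules, $G(0)\simeq|C|\simeq *$.

### Definition of the functors

The objects $C\times B\Gamma$, all of whose bimodules are $\mathrm{map}_C$, form a section of $\mathcal E\to\mathcal B$. Evaluating $LG$ on this section gives a functor $(\Gamma,C,n)\mapsto\mathbf T_n(\Gamma,C)$ on $\mathcal B$. Let $\mathbf T$ be its right Kan extension to $\mathfrak F^{op}\times\mathrm{Cat}^{\rm poly}$. Then
$$\mathbf T(\Gamma,C)\simeq\lim_n\mathbf T_n(\Gamma,C).\tag{2}$$
Indeed, this tower is initial in the comma category computing the Kan extension. The comma categories that test this are the contractible posets $\{n:n\ge|f||F|n'\}$. The same formula holds if we restrict to exact functors or to bounded categories. Define
$$\mathbf{TR}(C)=\mathbf T(\Gamma_1,C),\qquad\mathbf{TC}(C)=\lim_{\Gamma\in\mathfrak F^{op}}\mathbf T(\Gamma,C).$$
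Constant functors and the inclusion of $0$-simplices give maps $C^\simeq\to\mathrm{Map}(B\Gamma,C)\to\mathbf T(\Gamma,C)$. We obtain natural transformations on $\mathrm{Cat}^{\rm poly}$:
$$C^\simeq\to\mathbf{TC}(C)\to\mathbf{TR}(C).\tag{3}$$

### The standard family

A tuple $W=(W_s)$ of finite spectra is the same as a monoidal functor $w\mapsto W_w$ from $\Gamma$ to finite spectra. Let $C_W$ be the object with bimodules $W_s\otimes\mathrm{map}_C$. It arises from the spectral enrichment of $C$ by applying the lax monoidal functor $E\mapsto\coprod_w\Omega^\infty(W_w\otimes E)$. It is therefore functorial in $W$ and in exact functors, and is compatible with pullback in $\Gamma$.

The tuples $(\Gamma,W,C,n)$ form a weighted family $\mathcal E^{\rm std}$ over the subcategory of $\mathcal B$ on which $F$ is exact. Its fibres are $(\mathrm{Sp}^\omega)^I$. The map $\mathcal E^{\rm std}\to\mathcal E$ is exact on fibres. By Lemma 2.2,
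$$\mathbf T_n(\Gamma,C)\simeq L_n\big[W\mapsto G(C_W)\big](\mathbf 1),\qquad \mathbf 1=(\mathbb S)_{s\in I},\tag{4}$$
naturally on that subcategory.

## 4. The derivatives of the unstable trace

For a bimodule $M$, put $THH(C,M)=\int^cM(c,c)$. For $M=\mathrm{map}_C$ this is $THH(C)$; see [HNS].

A *cycle* is a nonempty cyclically ordered subset of $\{1,\dots,k\}$. We regard it as a word starting at its least element. For $M=(M_1,\dots,M_k)$, a cycle $\gamma$ determines a morphism $\Gamma_1\to\Gamma_k$, and hence a map
$$\chi_\gamma\colon G(M)\to\int^c\Omega^\infty M_\gamma(c,c)\to\Omega^\infty THH(C,M_\gamma).$$
On $0$-simplices, $\chi_\gamma$ takes the trace of the product along $\gamma$.

The next result is a spectral analogue of the classical description of multilinear invariants of matrices as products of traces.

**Proposition 4.1.** *For every $C$ and $k\geq 1$, the map*
$$\Sigma^\infty_+G(M_1,\dots,M_k)\longrightarrow R(M):=\bigoplus_{\pi\in\Sigma_k}\ \bigotimes_{\gamma\text{ a cycle of }\pi}THH(C,M_\gamma),$$
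*whose components are the products of the $\chi_\gamma$, is the multilinearization.*

*Proof.* By (1), the source is $\int^c\bigotimes_i\Sigma^\infty_+\Omega^\infty M_i(c,c)$. Its multilinearization is therefore
$$J(M)=\int^c\bigotimes_iM_i(c,c).$$
Since $R$ is exact in each variable, we get a map $J\to R$. Both functors preserve colimits in each variable. So it suffices to treat the generators
$$M_i(x,y)=\mathrm{map}(x,a_i)\otimes\mathrm{map}(b_i,y).$$

Put $N_i(x,y)=\mathrm{Map}(x,a_i)\times\mathrm{Map}(b_i,y)$, with its canonical map to $\Omega^\infty M_i$. The composite $\Sigma^\infty_+G(N)\to J(M)$ is the multilinearization in the $2k$ variables $a_i,b_i$, because this holds under the coend sign.

We can also compute this multilinearization in two steps. Put $b=\bigoplus_i b_i$, with inclusions $\iota_i\colon b_i\to b$. The co-Yoneda lemma gives
$$G(N)\simeq\prod_j\mathrm{Map}(b,a_j).$$
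Linearizing its suspension spectrum in the $a_j$ gives
$$\Phi=\bigotimes_j\mathrm{map}(b,a_j)=\bigoplus_{g\colon\{1,\dots,k\}\to\{1,\dots,k\}}\ \bigotimes_j\mathrm{map}(b_{g(j)},a_j).$$
If $g$ is not bijective, its summand is constant in some $b_i$. If $g$ is bijective, its summand is exact in every $b_i$. Hence $\Phi\to J(M)$ restricts to an equivalence on the sum of the bijective summands.

Now fix the $b_i$ and compute the composite $\Phi\to R(M)$. Again by co-Yoneda,
$$R(M)=\bigoplus_\pi\bigotimes_i\mathrm{map}(b_i,a_{\pi(i)}).$$
Naturally in the $a_j$, the equivalence $\prod_j\mathrm{Map}(b,a_j)\to G(N)$ factors through $G_0(N)$. It sends $(u_j)_j$ to the object $b$ with the points $(u_j,\iota_j)\in N_j(b,b)$. Taking traces of products shows that the $\pi$-component of its image in $R(M)$ is
$$\bigotimes_i\,u_{\pi(i)}\circ\iota_i .$$
Thus the $\pi$-component of $\Phi\to R(M)$ is the projection to the summand $g=\pi^{-1}$. So $\Phi\to R(M)$ also restricts to an equivalence on the bijective summands. It follows that $J(M)\simeq R(M)$. ∎

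We use the universal property of K-theory from [BGMN]. A functor on $\mathrm{Cat}^{\rm perf}$ is *additive* if it preserves finite products, splits semiorthogonal decompositions, and is grouplike. The map $C^\simeq\to K(C)$ is the initial map to an additive functor. This holds both on $\mathrm{Cat}^{\rm perf}$ and on $\mathrm{Cat}^{\rm poly}$, where additivity refers to the restriction to exact functors.

**Corollary 4.2.** *The functor $\mathbf{TC}$ is additive. Hence (3) factors uniquely through a natural transformation $K\to\mathbf{TC}$ on $\mathrm{Cat}^{\rm poly}$.*

*Proof.* The functor $C\mapsto G(C_W)$ preserves finite products. By Lemma 2.1(c), (2) and (4), so does $\mathbf{TC}$.

By (1), $G(C_W)$ depends only on $\bigoplus_sW_s$. Proposition 4.1 expresses the multilinearized cross effects of its suspension spectrum through the spectra $W_\gamma\otimes THH(C)$. By Lemma 2.1(d), $\mathbf{TC}$ therefore inverts exact functors that induce equivalences on $THH$.

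These two properties imply additivity. For a semiorthogonal decomposition of $C$ into $C_1$ and $C_2$, the sum functor $C_1\times C_2\to C$ is a $THH$-equivalence. So is the shear functor $(x,y)\mapsto(x,x\oplus y)$ on $C\times C$, which gives grouplikeness. ∎

## 5. Comparison with cyclotomic spectra

Throughout this section we work on the standard family.

### The character map

Put $V=\bigoplus_sW_s^\vee$, and let $T(V)$ be its tensor algebra. The functor $C\mapsto G_q(C_W)$ on $\mathrm{Cat}^{\rm perf}$ is corepresented by a category $A^q(W)$. Explicitly, $A^q(W)$ consists of the perfect modules over the free spectral category with a copy of $\mathbb S$ on each edge $i\to i+1$ and with $V$ on the edge $q\to0$. In particular, $A^0(W)=\mathrm{Perf}(T(V))$.

By Yoneda, $A^\bullet(W)$ is cosimplicial and depends contravariantly on $(\Gamma,W)$. Using the map $0\to W$, define cyclotomic spectra
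$$Y^q(W)=\mathrm{fib}\big(THH(A^q(W))\to THH(A^q(0))\big).$$

**Lemma 5.1.** *The cosimplicial object $Y^\bullet(W)$ is constant. Its value is $Y(W):=\widetilde{THH}(T(V))$.*

*Proof.* The object $q$ has endomorphism ring $T(V)$. So the last vertex induces a fully faithful functor $A^0(W)\to A^q(W)$. Its quotient corepresents the data with $c_q=0$, namely chains $c_0\to\dots\to c_{q-1}$. This quotient is independent of $W$. Since $THH$ is localizing [BM], the map $Y^0\to Y^q$ is an equivalence. Its retraction $Y^q\to Y^0$ is then an equivalence, and hence so are all the structure maps. ∎

Let $X=X(C)$ be $THH(C)$ in the integral case, and its $p$-completion in $\mathrm{CycSp}$ in the other case. For bounded $C$ this completion is computed on underlying spectra. Put
$$h(W)=\mathrm{map}_{\rm CycSp}(Y(W),X),\qquad H(W,C)=\Omega^\infty h(W).$$
Applying $THH$ gives simplicial maps
$$G_q(C_W)=\mathrm{Map}(A^q(W),C)\to\mathrm{Map}_{\rm CycSp}(Y^q(W),X).$$
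By Lemma 5.1, their realization is a natural transformation
$$\mathrm{ch}\colon G\to H$$
on all of $\mathcal E^{\rm std}$.

For fixed $\Gamma$, the simplicial functor $G_\bullet(C_W)$ depends only on $\bigoplus_sW_s$. The same therefore holds for $H$ and $\mathrm{ch}$. We also write $W$ for this sum.

### The Taylor tower of the target

**Lemma 5.2.** *Let $C$ be bounded. Then $h=\lim_nh_n$ for a tower with $h_0=0$ and*
$$\mathrm{fib}(h_n\to h_{n-1})(W)\simeq(W^{\otimes n}\otimes X)_{hC_n}.$$
*Moreover $h_n\simeq P_nh$ and $L_nH\simeq\Omega^\infty h_n$. In particular, $H\simeq\lim_nL_nH$.*

*Proof.* We recall the standard computation of $THH(T(V))$. The weight $r$ part of the cyclic bar construction, for $r\geq1$, is freely generated as a cyclic object by the $C_r$-spectrum $V^{\otimes r}$ in degree $r-1$. Hence, with $\mathbb T$ the circle,
$$Y(W)=\bigoplus_{r\ge1}\mathbb T_+\wedge_{C_r}V^{\otimes r}.$$
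The Frobenius at a prime $\ell$ is induced levelwise by the Tate diagonal [NS, §III.2]. It thus multiplies weights by $\ell$, and on the generator it is the Tate diagonal $V^{\otimes r}\to(V^{\otimes\ell r})^{tC_\ell}$.

By [NS, II.1.5], $h(W)$ is therefore the equalizer of
$$\prod_r(W^{\otimes r}\otimes X)^{hC_r}\rightrightarrows\prod_{\ell,r}(W^{\otimes r}\otimes X^{tC_\ell})^{hC_r}.\tag{5}$$
The $(\ell,r)$-component of the first map applies the Frobenius of $X$ to the factor $r$. That of the second applies to the factor $\ell r$ the canonical map to the $C_\ell$-Tate construction, followed by
$$\theta\colon(W^{\otimes\ell r}\otimes X)^{tC_\ell}\to W^{\otimes r}\otimes X^{tC_\ell}.$$
Here $\theta$ is given by pairing with the Tate diagonal of $V^{\otimes r}$. It is the case $U=W^{\otimes r}$ of a natural map $(U^{\otimes\ell}\otimes X)^{tC_\ell}\to U\otimes X^{tC_\ell}$ for finite spectra $U$. Both sides are exact in $U$, and the map is the identity for $U=\mathbb S$. So $\theta$ is an equivalence.

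Define $h_n$ by retaining the factors with $r\le n$ on the left of (5), and those with $\ell r\le n$ on the right. For $E=W^{\otimes n}\otimes X$, the $n$th layer is the fibre of
$$E^{hC_n}\to\prod_{\ell\mid n}(E^{tC_\ell})^{hC_{n/\ell}}.$$
Since $E$ is bounded below, the target is $E^{tC_n}$, by primary decomposition and [NS, Lemma II.4.1]. So the layer is $E_{hC_n}$, mapping to $E^{hC_n}$ by the norm.

In particular, $h_n$ is $n$-excisive. It has complete values, since homotopy orbits by a finite group preserve bounded below complete spectra.

Suppose $X$ is $(-c)$-connective. For $m$-connective $W$ with $m\ge0$, the fibre of $h(W)\to h_n(W)$ is $((n+1)m-c-1)$-connective. Goodwillie's operator $T_n$ evaluates a functor on sums of copies of $\Sigma W$, and then takes a limit that lowers connectivity by at most $n$. Thus, once the arguments are connective, each further iteration improves the estimate by one. It follows that $P_n=\mathrm{colim}_jT_n^j$ kills the fibre.

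Hence $P_nh\simeq h_n$. Since $\Omega^\infty$ commutes with $P_n$, the map $H\to\Omega^\infty h_n$ is an $n$-equivalence with $n$-local target. ∎

For $W=\mathbb S$, the equalizer (5) and its truncations are the formulas for $TR(X)$ and $TR^{\le n}(X)$ in [KMN].

Now take $\Gamma=\Gamma_k$. For a cycle $\gamma$, restriction along $W_\gamma^\vee\to T(V)\to THH(T(V))$, which lands in $Y(W)$, gives a *ghost map*
$$\mathrm{gh}_\gamma\colon h(W)\to z_\gamma:=W_\gamma\otimes X.$$

**Lemma 5.3.** *For bounded $C$, the products of the ghost maps exhibit*
$$\Sigma^\infty_+H(W_1,\dots,W_k,C)\to\bigoplus_{\pi\in\Sigma_k}\ \bigotimes_{\gamma\text{ a cycle of }\pi}z_\gamma$$
*as the multilinearization in the $W_i$.*

*Proof.* Let $P$ denote the operation of applying $P_1$ in each variable. A functor that is $1$-excisive in each of $k$ variables is $k$-excisive. So $Ph\simeq Ph_k$.

The $r$th layer of $h_k$ splits according to cyclic words of length $r$. A word with a repeated letter contributes a summand that is homogeneous of degree at least two in that variable, and $P$ kills it. The remaining summands are the $z_\gamma$ for cycles of length $r$. On this layer, $\mathrm{gh}_\gamma$ is the norm followed by projection to one word. Since $C_r$ acts freely on the rotations of $\gamma$, it is the projection onto $z_\gamma$. By induction up the tower,
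$$Ph\simeq z:=\prod_\gamma z_\gamma .$$
As $P$ commutes with $\Omega^\infty$, the map $H\to\Omega^\infty z$ induces an equivalence on maps into $\Omega^\infty E$ for every multi-exact $E$. So we may replace $H$ by $\Omega^\infty z$.

We have
$$\Sigma^\infty_+\Omega^\infty z=\bigotimes_\gamma(\mathbb S\oplus\Sigma^\infty\Omega^\infty z_\gamma),$$
which is a sum indexed by sets of cycles. If some letter occurs in none of the cycles, the summand is constant in that variable. If some letter occurs in two of them, the summand is a tensor product of two reduced functors of that variable. In both cases its linearization vanishes. The remaining sets are the cycle decompositions of permutations, and their summands multilinearize to $\bigotimes_\gamma z_\gamma$. ∎

### The character map is a local equivalence

**Lemma 5.4.** *For $X=THH(C)$, there is a homotopy $\Omega^\infty\mathrm{gh}_\gamma\circ\mathrm{ch}\simeq\chi_\gamma$, natural in $W$ and $C$.*

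*Proof.* The two maps agree naturally on $G_0$, since both take the class in $THH(C)$ of the product along $\gamma$. It suffices to show that a transformation $G(C_W)\to\Omega^\infty(W_\gamma\otimes THH(C))$, natural in $W$ and $C$, is determined by its restriction to $G_0$.

For a spectrum $U$, Yoneda identifies the spectrum of transformations $\Sigma^\infty_+G(C_W)\to U\otimes THH(C)$ natural in $C$ with
$$\mathrm{Tot}\big(U\otimes THH(A^\bullet(W))\big).$$
The maps $0\to W\to0$ and Lemma 5.1 split this spectrum, naturally in $U$ and $W$, as
$$\big(U\otimes Y(W)\big)\ \oplus\ \mathrm{Tot}\big(U\otimes THH(A^\bullet(0))\big).$$
Since $G(C_0)\simeq *$, the second summand is the limit of $U\otimes THH(-)$ over $\mathrm{Cat}^{\rm perf}$. It vanishes because the zero category is initial.

So restriction to cosimplicial degree $0$ is the inclusion of a summand, naturally in $U$ and $W$. Taking the end over $W$, with $U=W_\gamma$, proves the claim. ∎

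**Proposition 5.5.** *For bounded $C$ and any $\Gamma$, the map $\mathrm{ch}\colon G(C_W)\to H(W,C)$ is an $n$-equivalence of functors of $W$, for all $n$.*

*Proof.* Both sides are contractible at $W=0$. The map depends only on $\bigoplus_sW_s$, so the criterion of Lemma 2.1(d) can be checked on the monoids $\Gamma_k$. By Proposition 4.1 and Lemmas 5.3 and 5.4, the multilinearization of $\Sigma^\infty_+\mathrm{ch}$ is the canonical map
$$\bigoplus_\pi\bigotimes_\gamma\big(W_\gamma\otimes THH(C)\big)\to\bigoplus_\pi\bigotimes_\gamma(W_\gamma\otimes X).$$
This is the identity in the integral case, and an equivalence mod $p$ in the other. ∎

## 6. Proof of Theorems A and B

**Identifying the values.** Apply $L$ to $\mathrm{ch}$ on the standard family, evaluate at $W=\mathbf 1$, and take right Kan extensions as in (2). We obtain maps
$$\mathbf T(\Gamma,C)\longrightarrow\lim_n(L_nH)(\mathbf 1,C)\longleftarrow H(\mathbf 1,C)=\mathrm{Map}_{\rm CycSp}\big(\widetilde{THH}(\mathbb S[\Gamma]),X(C)\big),\tag{6}$$
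natural on $\mathfrak F^{op}\times\mathrm{Cat}^{\rm perf}$. Here reduced $THH$ refers to the augmentation sending all letters to $0$.

For bounded $C$, both maps are equivalences, by Proposition 5.5 and Lemma 5.2. Taking $\Gamma=\Gamma_1$ identifies $\mathbf{TR}(C)$ with $\Omega^\infty TR(X)$. The same two results identify $\mathbf T_n(\Gamma_1,C)$ with $\Omega^\infty TR^{\le n}(X)$.

To identify $\mathbf{TC}$, we claim that sending all letters to $1$ induces an equivalence of cyclotomic spectra
$$\mathop{\rm colim}_{\Gamma\in\mathfrak F}\widetilde{THH}(\mathbb S[\Gamma])\xrightarrow{\ \simeq\ }\mathbb S.\tag{7}$$
The category $\mathfrak F$ is nonempty and has binary coproducts, so it is sifted. The set of nonempty words of $\Gamma$ is $\mathrm{Hom}_{\mathfrak F}(\Gamma_1,\Gamma)$. This functor is corepresentable, so its colimit in spaces is contractible. Hence the homotopy colimit of the monoids $\Gamma$ is the discrete monoid $\{1,e\}$ with $e^2=e$.

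The monoid ring of $\{1,e\}$ is $\mathbb S\times\mathbb S$, with projections given by $e\mapsto0$ and $e\mapsto1$. Since $THH$ preserves sifted colimits and finite products of rings, (7) follows.

Taking the limit of (6) over $\Gamma$ now gives $\mathbf{TC}(C)\simeq\Omega^\infty TC(X)$ for bounded $C$. The projection to $\mathbf{TR}$ becomes the canonical map, induced by $t\mapsto1$. In the $p$-complete case, mapping spectra into $X$ are the $p$-completions of those into $THH(C)$, and likewise for the truncations. In the integral case, (1), (4) and Lemma 2.1(e) now give Theorem B.

**Identifying the trace.** Let $\widehat H(C)$ be the limit over $\Gamma$ of the middle term of (6). It preserves finite products by Lemma 2.1(c), and it inverts $THH$-equivalences. So it is additive, as in Corollary 4.2.

By construction, the composite $C^\simeq\to\mathbf{TC}(C)\to\widehat H(C)$ factors through $\Omega^\infty TC(X)$. The factorization sends an object $c$ to the map on $THH$ induced by the exact functor $\mathrm{Sp}^\omega\to C$ classifying $c$. This is the restriction of the cyclotomic trace to $C^\simeq$ [BGT].

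By the universal property of $K$ on $\mathrm{Cat}^{\rm perf}$, the map of Corollary 4.2 and the cyclotomic trace agree after composition to $\widehat H$. On bounded categories both maps to $\widehat H$ are equivalences, so the two traces agree there.

**Properties 1–3.** The Frobenius maps are induced by the endomorphisms $t\mapsto t^r$ of $\Gamma_1$. The class of an endomorphism is its image under $\mathrm{Map}(B\Gamma_1,C)\to\mathbf T(\Gamma_1,C)$. Both constructions are natural on $\mathrm{Cat}^{\rm poly}$, which proves property 1.

Property 2 follows from the morphisms $(\Gamma_1,C,dn)\to(\Gamma_1,D,n)$ of $\mathcal B$.

For property 3, regard $F'\to F$ as one polynomial functor to the bounded category $\mathrm{Fun}(\Delta^1,D)$. Then apply ordinary additivity to the exact functors source, target and cofibre.

**Property 4.** It suffices to treat the universal biexact functor $\mu\colon C\times D\to C\otimes D$. The category $C\otimes D$ is bounded, because $THH$ is symmetric monoidal.

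Form a weighted family whose base has objects $(\Gamma,i,n)$, with $i\in\{0<1\}$, and morphisms subject to $n\ge2^{i'-i}|f|\,n'$. Its fibre for $i=0$ consists of pairs of tuples $(W,W')$ of finite spectra. Its fibre for $i=1$ consists of single tuples. Transport from $0$ to $1$ is the letterwise tensor product, which is quadratic. The functors
$$C_W\times_{B\Gamma}D_{W'}\to(C\otimes D)_{W\otimes W'}$$
define a map from this family to $\mathcal E$. It is exact on fibres, so $\mu_*$ can be computed on this family.

On $G_q$, these functors are corepresented by exact functors $A^q(W\otimes W')\to A^q(W)\otimes A^q(W')$. Applying $THH$ and taking reduced parts in both variables gives $Y(W\otimes W')\to Y(W)\otimes Y(W')$. We obtain a pairing
$$H(W,C)\times H(W',D)\to H(W\otimes W',C\otimes D)$$
compatible with $\mathrm{ch}$. Thus $H$ and $\mathrm{ch}$ extend to the new family.

By Lemma 2.1(b),(c), the conclusions of Proposition 5.5 and the equivalence $H\simeq\lim_n L_nH$ hold on all its fibres. The argument for (6) therefore identifies $\mu_*$ with this pairing at $W=W'=\mathbf 1$.

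There the pairing is induced by the diagonal of $\Gamma$. For $\Gamma_1$ this is the usual product on $TR$. The diagonals are compatible with the maps to $\mathbb S$ in (7), so the limit over $\Gamma$ is the usual product on $TC$. This completes the proof of Theorem A. ∎

## 7. Consequences

### λ-operations

**Corollary 7.1.** *Let $Z$ be a qcqs scheme. Derived exterior powers make $\Omega^\infty TC(Z)$ and $\Omega^\infty TR(Z)$ into λ-ring objects in the homotopy category of spaces, with their usual ring structures. The maps*
$$K(Z)\to\Omega^\infty TC(Z)\to\Omega^\infty TR(Z)$$
*are maps of λ-rings. The same holds for $p$-completed $TC$ and $TR$.*

*Proof.* A polynomial functor on finitely generated projective modules extends uniquely to perfect complexes [BGMN, Theorem 2.19]. Apply this to strict polynomial functors over $\mathbb Z$ with finitely generated free values. By uniqueness, the extensions commute with base change, so they glue to polynomial functors on $\mathrm{Perf}(Z)$. They respect tensor products and composition, and short exact sequences give cofibre sequences. The same holds in two variables.

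The Grothendieck ring of one-variable strict polynomial functors is the ring of symmetric functions, via characters [HKT, §8]. By Theorem A, it maps homomorphically to the ring of operations, and composition of functors corresponds to composition of operations. This gives the universal formula for $\lambda^k\lambda^l$.

The decomposition of $\Lambda^k(P\oplus Q)$ gives the formula for $\lambda^k(x+y)$. The Cauchy filtration of $\Lambda^k(P\otimes Q)$ [ABW] gives the formula for $\lambda^k(xy)$. The identities $\lambda^0=1$, $\lambda^1=\mathrm{id}$ and $\lambda^k(1)=0$ for $k>1$ hold on the level of functors and objects. Compatibility with the trace is the naturality in Theorem A. ∎

### Witt vectors

For any ring $A$, the group $\pi_0TR^{\le n}(A)$ is the group $W_{\le n}(A)$ of truncated big Witt vectors [HM, DKNP]. For commutative $A$, we identify it with the power series with constant term $1$, modulo $t^{n+1}$. The class of an endomorphism $\varphi$ is then $\det(1-t\varphi)$ [CLMPZ].

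**Corollary 7.2.** *Let $A,B$ be rings, and let $F\colon\mathrm{Proj}(A)\to\mathrm{Proj}(B)$ be a functor of Eilenberg–MacLane degree at most $d$, where $d\geq1$, between their categories of finitely generated projective modules. Then $F$ induces functorial maps*
$$W_{\le dn}(A)\to W_{\le n}(B),\qquad[\varphi]\mapsto[F(\varphi)].$$
*In particular, for commutative rings, $\det(1-tF(\varphi))$ modulo $t^{n+1}$ depends only on $\det(1-t\varphi)$ modulo $t^{dn+1}$. The bound $dn$ is optimal.*

*Proof.* Extend $F$ to perfect complexes and apply properties 1 and 2 of Theorem A.

For optimality, take $F=\Lambda^d$ over $\mathbb Q$, and choose $\varphi$ with $\det(1-t\varphi)=1-t^{dn}$. Then $\varphi$ and $0$ have the same class in $W_{\le dn-1}$. But $\det(1-t\varphi^n)=(1-t^d)^n$, so $\mathrm{tr}(F(\varphi)^n)=\pm n\neq0$. ∎

These maps agree with those of [DMP] in the following situation. Let $A,B$ be commutative, and suppose $\mathrm{tr}\,F(\varphi)=f(\mathrm{tr}\,\varphi)$ for a multiplicative polynomial law $f$. This holds, for example, for the norm along a finite étale extension. On classes of endomorphisms, $F_*$ then applies $f$ to each ghost coordinate. These classes exhaust every $W_{\le m}(A)$, by companion matrices. Hence $F_*=W(f)$ whenever $B$ is torsion-free.

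### Polynomial laws do not suffice

The construction of [DMP] satisfies $W(f\cdot g)=W(f)\cdot W(g)$. With this property, it has no analogue on higher homotopy groups.

**Proposition 7.3.** *Let $E$ be one of $K$, $\Omega^\infty TC$ and $\Omega^\infty TR$, regarded as a functor from commutative rings to the homotopy category of spaces. Then $E$ has no extension to multiplicative polynomial laws satisfying $E(f\cdot g)=E(f)\cdot E(g)$.*

*Proof.* Let $A=\mathbb Q[x^{\pm1},y^{\pm1}]$ and $B=(A\otimes A)^{\Sigma_2}$. The law $a\mapsto a\otimes a$ is the product of the two inclusions $i_1,i_2\colon A\to A\otimes A$, and it factors through $B$.

Suppose an extension exists. On $\pi_2$ at the base point $1$, this law induces $i_{1*}+i_{2*}$. So this sum takes values in the image of $\pi_2E(B)$.

Apply it to the image of the symbol $\{x,y\}\in K_2(A)$, and use the natural maps $\pi_2E\to HH_2(-/\mathbb Q)\to\Omega^2$. We find that
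$$\omega=d\log x_1\wedge d\log y_1+d\log x_2\wedge d\log y_2$$
is pulled back from $\mathrm{Spec}\,B$. At the point $x_i=y_i=1$, the differentials of all invariant functions vanish on the tangent vectors $\partial_{x_1}-\partial_{x_2}$ and $\partial_{y_1}-\partial_{y_2}$. But $\omega$ takes the value $2$ on this pair, a contradiction. ∎

## References

- [ABW] K. Akin, D. Buchsbaum, J. Weyman, *Schur functors and Schur complexes*, Adv. Math. 44 (1982).
- [AF] D. Ayala, J. Francis, *Fibrations of ∞-categories*, arXiv:1702.02681.
- [BGMN] C. Barwick, S. Glasman, A. Mathew, T. Nikolaus, *K-theory and polynomial functors*, arXiv:2102.00936.
- [BGT] A. Blumberg, D. Gepner, G. Tabuada, *A universal characterization of higher algebraic K-theory*, Geom. Topol. 17 (2013).
- [BM] A. Blumberg, M. Mandell, *Localization theorems in topological Hochschild homology and topological cyclic homology*, Geom. Topol. 16 (2012).
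- [CHW] G. Cortiñas, C. Haesemeyer, C. Weibel, *Infinitesimal cohomology and the Chern character to negative cyclic homology*, Math. Ann. 344 (2009).
- [CLMPZ] J. Campbell, J. Lind, C. Malkiewich, K. Ponto, I. Zakharevich, *K-theory of endomorphisms, the TR-trace, and zeta functions*, arXiv:2005.04334.
- [CMM] D. Clausen, A. Mathew, M. Morrow, *K-theory and topological cyclic homology of henselian pairs*, J. Amer. Math. Soc. 34 (2021).
- [DKNP] E. Dotto, A. Krause, T. Nikolaus, I. Patchkoria, *Witt vectors with coefficients and TR*.
- [DMP] E. Dotto, K. Moi, I. Patchkoria, *Witt vectors, polynomial maps, and real topological Hochschild homology*, arXiv:1901.02195.
- [G] T. Goodwillie, *Calculus III: Taylor series*, Geom. Topol. 7 (2003).
- [HA] J. Lurie, *Higher Algebra*.
- [HKT] T. Harris, B. Köck, L. Taelman, *Exterior power operations on higher K-groups via binary complexes*, Ann. K-Theory 2 (2017).
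- [HM] L. Hesselholt, I. Madsen, *On the K-theory of finite algebras over Witt vectors of perfect fields*, Topology 36 (1997).
- [HNS] Y. Harpaz, T. Nikolaus, V. Saunier, *Trace methods for stable categories I*, arXiv:2411.04743.
- [HR] K. Hilman, M. Ramzi, *Equivariant localizing motives and multiplicative norms on algebraic K-theory*, arXiv:2603.15873.
- [HTT] J. Lurie, *Higher Topos Theory*.
- [KMN] A. Krause, J. McCandless, T. Nikolaus, *Polygonic spectra and TR with coefficients*, arXiv:2302.07686.
- [LM] A. Lindenstrauss, R. McCarthy, *On the Taylor tower of relative K-theory*, arXiv:0903.2248.
- [Mc] J. McCandless, *On curves in K-theory and TR*, J. Eur. Math. Soc., doi:10.4171/JEMS/1347.
- [NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
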